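\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\s}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\const}{\operatorname{const}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Spatial embeddings of nuclear $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize
{\bf Abstract.} We show that if a separable nuclear $C^*$-algebra $A$ on a separable Hilbert space is contained in a $C^*$-algebra $B$ up to a sufficiently small error $\g$, then $UAU^*\subset B$ for some unitary operator $U$. On any prescribed finite subset of the unit ball of $A$ one can achieve $\|UaU^*-a\|\le\const\g$. This order is optimal and replaces the known order $\g^{1/2}$. The same estimate holds for close algebras, with $UAU^*=B$. The Hilbert space has to be separable: we construct arbitrarily close separable AF algebras that are not unitarily conjugate.

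\begin{center}{\bf Plongements spatiaux de $C^*$-alg\`ebres nucl\'eaires}\end{center}

{\bf R\'esum\'e.} Sur un espace de Hilbert s\'eparable, si une $C^*$-alg\`ebre nucl\'eaire s\'eparable $A$ est contenue dans une $C^*$-alg\`ebre $B$ \`a une petite erreur $\g$ pr\`es, il existe un unitaire $U$ tel que $UAU^*\subset B$. On peut imposer l'estimation optimale $\|UaU^*-a\|\le\const\g$ sur une partie finie donn\'ee de la boule unit\'e. Pour deux alg\`ebres proches, on obtient $UAU^*=B$. Un contre-exemple montre que la s\'eparabilit\'e de l'espace est indispensable.
\par}

\section{\bf Introduction}

A small perturbation of a $C^*$-algebra need not come from a small unitary rotation. For $C^*$-algebras $A$ and $B$ on a Hilbert space $H$, write $A\subset_\g B$ if
$$
\dist(a,B)\le\g\|a\|,\quad a\in A.
$$
This relation is called a {\it near inclusion}. We say that $A$ and $B$ are {\it $\g$-close} if $A\subset_\g B$ and $B\subset_\g A$. Kadison and Kastler \cite{KK} raised the problem of whether sufficiently close algebras are unitarily conjugate. Choi and Christensen \cite{CC} found arbitrarily close nonseparable algebras that are not even isomorphic. Johnson \cite{J1} found arbitrarily close separable nuclear algebras that are not conjugate by any unitary operator near the identity.

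The main positive result is due to Christensen, Sinclair, Smith, White and Winter \cite{CSSWW}. If $A$ is separable and nuclear and $B$ is $\g$-close to $A$ with $\g$ small, then for each finite subset $X$ of the unit ball of $A$ there is a $*$-isomorphism $\theta:A\to B$ such that
\begin{equation}\label{root}
\|\theta(a)-a\|\le\const\g^{1/2},\quad a\in X.
\end{equation}
If $H$ is separable, then $A$ and $B$ are also unitarily conjugate.

Less is known under the one-sided hypothesis $A\subset_\g B$. An abstract embedding of $A$ in $B$ was obtained in \cite{CSSWW} for separable algebras of finite nuclear dimension. Hirshberg, Kirchberg and White \cite{HKW} extended this to all separable nuclear algebras, again with the estimate \eqref{root}; see \cite{C} and \cite{J2} for earlier special cases. These papers leave open whether an embedding can be {\it spatial}, that is, implemented by a unitary operator on $H$. To the best of our knowledge, this problem has remained unsolved.

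We solve it in the affirmative. If $A$ is separable and nuclear, $H$ is separable, and $A\subset_\g B$ with $\g$ below an absolute constant, then there is a unitary operator $U$ for which
\begin{equation}\label{lin}
UAU^*\subset B\quad\mbox{and}\quad\|UaU^*-a\|\le\const\g,\quad a\in X.
\end{equation}
Nothing is assumed about $B$. Moreover, the unitary operators that conjugate $A$ into $B$ accumulate, in the strong operator topology, at a unitary operator $W$ with $\|W-I\|\le\const\g$ (Theorem \ref{main}). For close algebras we get $UAU^*=B$, and so the exponent $1/2$ in \eqref{root} can be replaced with the optimal exponent $1$ (Theorem \ref{close}).

The proof of \eqref{lin} rests on two classical results. The first is Christensen's theorem on von Neumann algebras \cite[Theorem 4.3]{C}.

{\it There are absolute constants $\g_1>0$ and $c_1\ge1$ with the following property. If $M$ and $N$ are von Neumann algebras on a Hilbert space, $M$ is injective, and $M\subset_\g N$ with $0<\g\le\g_1$, then there is a unitary operator $v\in(M\cup N)''$ such that}
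\begin{equation}\label{chr}
vMv^*\subset N,\qquad\|v-I\|\le c_1\g.
\end{equation}

The second is Haagerup's amenability theorem \cite[Theorem 3.1]{H}, in the form given in \cite[\S\,3]{CSSWW}.

{\it Let $A$ be a unital nuclear $C^*$-algebra, let $X\subset A$ be finite, and let $\e>0$. Then there are finitely many contractions $s_i\in A$ and numbers $\la_i\ge0$ with sum $1$ such that}
\begin{equation}\label{diag}
\Big\|\sum_i\la_is_i^*s_i-I\Big\|\le\e,\qquad
\Big\|\sum_i\la_i(xs_i^*\otimes s_i-s_i^*\otimes s_ix)\Big\|_{A\widehat\otimes A}\le\e,\quad x\in X.
\end{equation}
Here $\widehat\otimes$ is the projective tensor product. We call such a family an {\it $(X,\e)$-diagonal}. We also use two standard properties of a unital nuclear algebra $A$ (see \cite{BO}): its bidual is injective, and its identity map is a pointwise norm limit of compositions $A\to M_k\to A$ of unital completely positive (ucp) maps.

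From \cite[\S\S\,3--4]{CSSWW} we borrow the averaging of Stinespring projections and of intertwiners over a diagonal, which goes back to Christensen, and the approximate intertwining scheme. The passage from the bidual to the algebra by convexity is in the spirit of \cite{HKW}. The main new point is that our approximating maps stay near the inclusion in norm and, at the same time, converge strongly to a spatial homomorphism. This forces the infinite product of intertwiners to converge to a unitary operator. The linear estimate comes from the fact that the errors of order $\g^{1/2}$ in the Stinespring space enter only in pairs.

In the last section we turn to nonseparable Hilbert spaces. There the linear estimate survives, but the Kadison--Kastler problem has a negative answer already for separable AF algebras (Theorem \ref{ex}).

\section{\bf Estimates for completely positive maps}

In this section and the next one, $H$ is separable, $A$ and $B$ contain the identity operator $I$, the algebra $A$ is separable and nuclear, and $A\subset_\g B$. We put
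$$
\delta=2c_1\g,\qquad\kappa=225\delta,
$$
and assume that $0<\g\le\g_1$ and $\delta\le10^{-4}$. We fix a sequence $\{a_j\}$ dense in the unit ball of $A$ and a sequence $\{\xi_j\}$ dense in the unit sphere of $H$.

Let $C$ be the $C^*$-algebra generated by $A$ and $B$. We identify $A^{**}$ and $B^{**}$ with the weak-star closures of $A$ and $B$ in the von Neumann algebra $C^{**}$. Kaplansky's density theorem and weak-star compactness of balls give $A^{**}\subset_\g B^{**}$. By \eqref{chr}, there is a unitary element $v\in C^{**}$ such that $\|v-I\|\le c_1\g$ and
$$
\pi(a)=vav^*\in B^{**},\qquad\|\pi(a)-a\|\le\delta\|a\|,\quad a\in A.
$$
Let $W$ be the image of $v$ under the normal homomorphism $C^{**}\to C''$ that extends the identity representation. Then $W$ is a unitary operator in $(A\cup B)''$ and $\|W-I\|\le c_1\g$.

\begin{lem}\label{ws}
If a net of ucp maps $\f_\nu:A\to B$ satisfies $\f_\nu(a)\to WaW^*$ in the weak operator topology for all $a\in A$, then the convergence is strong.
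\end{lem}

\begin{proof}
By the Schwarz inequality, $\|\f_\nu(a)\xi\|^2\le(\f_\nu(a^*a)\xi,\xi)\to\|WaW^*\xi\|^2$. Together with the weak convergence of $\f_\nu(a)\xi$, this implies convergence in norm.
\end{proof}

\begin{thm}\label{cp}
There are ucp maps $\f_n:A\to B$, $n\ge1$, such that for every $a\in A$,
$$
\limsup_{n\to\infty}\|\f_n(a)-a\|\le\delta\|a\|\quad\mbox{and}\quad\f_n(a)\to WaW^*\ \mbox{strongly}.
$$
\end{thm}

\begin{proof}
Let $\mu:M_k\to B^{**}$ be a ucp map. Applying Kaplansky's theorem to the positive matrix $[\mu(e_{ij})]$, we find completely positive maps $\mu_\nu:M_k\to B$ that tend to $\mu$ pointwise in the weak-star topology. Then $\mu_\nu(1)\to I$ weakly in $B$. After passing to convex combinations of tails of the net, we may assume that $\mu_\nu(1)\to I$ in norm. Hence $\mu$ is the limit of the ucp maps $\mu_\nu(1)^{-1/2}\mu_\nu(\cdot)\mu_\nu(1)^{-1/2}$, which take values in $B$. Since $A$ is nuclear, it follows that $\pi$ is the pointwise weak-star limit of a net of ucp maps from $A$ to $B$.

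Let $\U_n$ be the convex set of all ucp maps $\f:A\to B$ such that
$$
\|(\f(a_i)-Wa_iW^*)\xi_j\|\le1/n,\quad i,j\le n.
$$
By Lemma \ref{ws}, $\U_n$ contains a tail of this net. Consider the convex subset
$$
K_n=\big\{\big(\f(a_i)-a_i\big)_{i\le n}:\ \f\in\U_n\big\}
$$
of the direct sum of $n$ copies of $C$, equipped with the maximum norm. Its weak-star closure in the bidual contains the point $(\pi(a_i)-a_i)_{i\le n}$, whose norm is at most $\delta$.

We claim that $K_n$ meets the open ball of radius $\delta+1/n$ about the origin. If it did not, the Hahn--Banach theorem would give a functional of norm one whose real part is at least $\delta+1/n$ on $K_n$. The same inequality would hold on the weak-star closure of $K_n$, which is impossible. Thus there is $\f_n\in\U_n$ with $\|\f_n(a_i)-a_i\|<\delta+1/n$ for $i\le n$. The maps $\f_n$ are contractive, so the assertion follows by density.
\end{proof}

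Our next aim is to make these maps asymptotically multiplicative.

\begin{lem}\label{gap}
Let $T$ be a self-adjoint operator with spectrum in $[0,\frac14]\cup[\frac34,1]$ and let $Q$ be its spectral projection for $[\frac34,1]$. Then $\|[Q,R]\|\le8\|[T,R]\|$ for every bounded operator $R$.
\end{lem}

\begin{proof}
On the circle $|\zeta-1|=\frac12$ the resolvent of $T$ has norm at most $4$, and
$$
[Q,R]=\frac1{2\pi\mathrm i}\int_{|\zeta-1|=1/2}(\zeta-T)^{-1}[T,R](\zeta-T)^{-1}\,d\zeta.\qedhere
$$
\end{proof}

\begin{thm}\label{mult}
There are ucp maps $\psi_n:A\to B$, $n\ge1$, such that for all $a,x\in A$,

{\rm(i)} $\|\psi_n(ax)-\psi_n(a)\psi_n(x)\|\to0$;

{\rm(ii)} $\limsup_n\|\psi_n(a)-a\|\le\kappa\|a\|$;

{\rm(iii)} $\psi_n(a)\to WaW^*$ strongly.
\end{thm}

\begin{proof}
Put $r=2\sqrt\delta\le1/50$. Fix $k\ge1$, let $X=\{a_1,\dots,a_k\}$ and $\e=r/k$, and choose an $(X,\e)$-diagonal $\{\la_i,s_i\}$. Let $\f=\f_n$ be a map from Theorem \ref{cp}, where $n=n(k)\ge k$ will be taken large. Consider its Stinespring representation $\f(a)=P\s(a)|_H$. Here $\s$ is a unital representation on a space $K\supset H$ and $P$ is the orthogonal projection onto $H$.

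For a contraction $y\in A$ we have
$$
\|(I-P)\s(y)P\|^2=\|\f(y^*y)-\f(y)^*\f(y)\|,
$$
and the upper limit of the right-hand side as $n\to\infty$ is at most $3\delta<r^2$. Applying this to $y$ and $y^*$, we see that for large $n$,
\begin{equation}\label{off}
\|[P,\s(y)]\|\le r,\quad y\in X\cup\{s_i\}.
\end{equation}
Define the positive contraction
$$
T=\sum_i\la_i\s(s_i)^*P\s(s_i).
$$
By \eqref{diag} and \eqref{off}, $\|T-P\|\le r+\e\le2r$ and $\|[T,\s(x)]\|\le\e$ for $x\in X$. In particular, the spectrum of $T$ lies in $[0,2r]\cup[1-2r,1]$. The projection $Q$ from Lemma \ref{gap} therefore satisfies
$$
\|Q-P\|\le4r,\qquad I-Q\le2(I-T),\qquad\|[Q,\s(x)]\|\le8\e,\quad x\in X.
$$
Let $h=(PQ|_H)^{1/2}$. Since $\|(I-Q)P\|\le4r$, we have
\begin{equation}\label{h}
0\le I-h\le I-h^2=P(I-Q)|_H\le16r^2I.
\end{equation}
The operator $V=Qh^{-1}:H\to K$ is an isometry, and $VV^*=Q$ because $\|Q-P\|<1$. Put
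$$
\psi_k(a)=V^*\s(a)V,\quad a\in A.
$$
The compression to $H$ of any word in $P$ and elements of $\s(A)$ is a product of values of $\f$. As $Q$ belongs to the $C^*$-algebra generated by $P$ and $\s(A)$, both $h$ and $PQ\s(a)Q|_H$ lie in $B$. Thus $\psi_k$ is a ucp map from $A$ to $B$. For $a\in A$ and $x\in X$,
$$
\|\psi_k(ax)-\psi_k(a)\psi_k(x)\|=\|V^*\s(a)(I-Q)\s(x)QV\|\le8\e\|a\|.
$$
This gives (i) by density.

Next, write $V=h+R$, where $R=(I-P)V$. Then $R^*R=I-h^2$, and so $\|R\|\le4r$. For $x\in X$,
$$
\psi_k(x)=h\f(x)h+hP\s(x)R+R^*\s(x)h+R^*\s(x)R.
$$
By \eqref{h}, the first term differs from $\f(x)$ by at most $32r^2$. The range of $R$ is orthogonal to $H$, so by \eqref{off} each of the two middle terms has norm at most $4r^2$. The last term has norm at most $16r^2$. Hence
$$
\|\psi_k(x)-\f_{n(k)}(x)\|\le56r^2=224\delta,\quad x\in X,
$$
and (ii) follows from Theorem \ref{cp}.

Finally, for a unit vector $\xi\in H$,
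$$
\|V\xi-\xi\|^2=2((I-h)\xi,\xi)\le4((I-T)\xi,\xi)=4\Big(1-\sum_i\la_i\|\f(s_i)\xi\|^2\Big).
$$
As $n\to\infty$, the right-hand side tends to $4(1-\sum_i\la_i\|s_iW^*\xi\|^2)\le4\e$. We may thus choose $n(k)$ so large that $\|V\xi_j-\xi_j\|\le3\sqrt\e$ for $j\le k$. Then
$$
\big|\big((\psi_k(a)-\f_{n(k)}(a))\xi_i,\xi_j\big)\big|\le6\sqrt\e\,\|a\|,\quad i,j\le k.
$$
Consequently, $\psi_k(a)\to WaW^*$ in the weak operator topology, and Lemma \ref{ws} gives (iii).
\end{proof}

The corresponding correction in \cite[\S\,3]{CSSWW} is estimated through $\|Q-P\|$, which is the source of the square root in \eqref{root}.

\section{\bf Estimates for intertwining operators}

We first record three inequalities for the polar decomposition.

\begin{lem}\label{pol}
Let $z$ be a contraction with $\|z-I\|\le\frac12$, and let $y=z|z|^{-1}$. Then $y$ is unitary, and for all vectors $\xi$ and bounded operators $R_1$, $R_2$,
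\begin{gather*}
\|y-I\|\le2\|z-I\|,\qquad\|y\xi-\xi\|\le2\|z\xi-\xi\|+\|z^*\xi-\xi\|,\\
\|R_1y-yR_2\|\le8\max\big\{\|R_1z-zR_2\|,\ \|R_1^*z-zR_2^*\|\big\}.
\end{gather*}
\end{lem}

\begin{proof}
The operator $z$ is invertible and $y-z=y(I-|z|)$. The first inequality holds because $(1-\|z-I\|)I\le|z|\le I$. The second one follows from
$$
\|(I-|z|)\xi\|\le\|(I-z^*z)\xi\|\le\|\xi-z^*\xi\|+\|\xi-z\xi\|.
$$
For the third one, apply Lemma \ref{gap} to
$$
T=\frac12\begin{pmatrix}I&z\\z^*&I\end{pmatrix},\qquad
Q=\frac12\begin{pmatrix}I&y\\y^*&I\end{pmatrix},\qquad
R=\begin{pmatrix}R_1&0\\0&R_2\end{pmatrix}.\qedhere
$$
\end{proof}

\begin{thm}\label{int}
Let $\psi_n$ be the maps from Theorem {\rm\ref{mult}}. For all finite sets $X\subset A$ and $\Xi\subset H$ and every $\e>0$ there is a number $N(X,\Xi,\e)$ with the following property. Whenever $m,n\ge N(X,\Xi,\e)$, there is a unitary operator $y\in B$ such that
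$$
\|y-I\|\le6\kappa,\qquad\|y\psi_n(x)y^*-\psi_m(x)\|\le\e,\quad x\in X,\qquad\|y\xi-\xi\|\le\e,\quad\xi\in\Xi.
$$
\end{thm}

\begin{proof}
We may assume that $X$ is closed under taking adjoints and that $\Xi$ lies in the unit ball. Take $0<\eta<\min\{\kappa,\e/8\}$ and an $(X,\eta)$-diagonal $\{\la_i,s_i\}$. Consider the contractions
$$
z_{mn}=\sum_i\la_i\psi_m(s_i^*)\psi_n(s_i)\in B.
$$
Let $m,n\to\infty$. By part (ii) of Theorem \ref{mult},
$$
\limsup\|z_{mn}-I\|\le2\kappa+\eta<3\kappa<\tfrac12.
$$
By part (i), for $x\in X$ we have, in norm,
$$
\psi_m(x)z_{mn}-z_{mn}\psi_n(x)=\sum_i\la_i\big(\psi_m(xs_i^*)\psi_n(s_i)-\psi_m(s_i^*)\psi_n(s_ix)\big)+o(1).
$$
The bilinear map $(a,a')\mapsto\psi_m(a)\psi_n(a')$ is contractive, so by \eqref{diag} the sum has norm at most $\eta$. By part (iii), both $z_{mn}$ and $z_{mn}^*$ converge strongly to $W(\sum_i\la_is_i^*s_i)W^*$, which is within $\eta$ of $I$. Lemma \ref{pol} now shows that $y=z_{mn}|z_{mn}|^{-1}$ has the required properties for large $m$ and $n$.
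\end{proof}

\section{\bf Perturbations on a separable Hilbert space}

We begin with the one-sided problem. The algebras are no longer assumed to be unital.

\begin{thm}\label{main}
There are absolute constants $\g_0>0$ and $c>0$ with the following property. Let $A$ and $B$ be $C^*$-algebras on a separable Hilbert space such that $A$ is separable and nuclear and $A\subset_\g B$, where $0<\g\le\g_0$. Then there are unitary operators $U_k\in(A\cup B)''$, $k\ge1$, such that

{\rm(a)} $U_kAU_k^*\subset B$ for all $k$;

{\rm(b)} $\limsup_k\|U_kaU_k^*-a\|\le c\g\|a\|$ for all $a\in A$;

{\rm(c)} $U_k$ converges strongly to a unitary operator $W$ with $\|W-I\|\le c\g$.
\end{thm}

\begin{proof}
Suppose first that $A$ and $B$ contain $I$, and keep the notation of Sections 2 and 3. Put $u_0=u_1=I$, $X_0=\varnothing$ and $n_0=0$. We proceed by induction. At step $k\ge1$ the unitary operator $u_{k-1}\in B$ is already known. Choose a finite set $X_k\subset A$ containing $X_{k-1}\cup\{a_k\}$, put
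$$
\Xi_k=\{\xi_j,\ u_{k-1}^*\xi_j:\ j\le k\},
$$
and choose $n_k>n_{k-1}$ with $n_k\ge N(X_k,\Xi_k,2^{-k})$. If $k\ge2$, apply Theorem \ref{int}, with the data of step $k-1$, to $m=n_{k-1}$ and $n=n_k$. Denote the resulting unitary operator by $y_{k-1}$ and put $u_k=u_{k-1}y_{k-1}$.

Define $\theta_k(a)=u_k\psi_{n_k}(a)u_k^*\in B$. For every $k\ge1$ we have
$$
\|y_k-I\|\le6\kappa<\tfrac12,\qquad\|\theta_{k+1}(x)-\theta_k(x)\|\le2^{-k},\quad x\in X_k,\qquad\|y_k\xi-\xi\|\le2^{-k},\quad\xi\in\Xi_k.
$$
The maps $\theta_k$ are contractive, so they converge pointwise in norm to a map $\theta:A\to B$, and
\begin{equation}\label{tail}
\|\theta(x)-\theta_k(x)\|\le2^{1-k},\quad x\in X_k.
\end{equation}

Let us show that both $u_k$ and $u_k^*$ converge strongly. Fix $j$ and let $k\ge j$. Then
$$
\|(u_{k+1}-u_k)\xi_j\|=\|(y_k-I)\xi_j\|\le2^{-k}.
$$
For the adjoints, put $d_k=\|(u_{k+1}^*-u_k^*)\xi_j\|=\|(y_k-I)u_k^*\xi_j\|$. The vector $u_k^*\xi_j$ need not lie in $\Xi_k$, but $u_{k-1}^*\xi_j$ does. Hence
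$$
d_k\le\|(y_k-I)u_{k-1}^*\xi_j\|+\|y_k-I\|\,d_{k-1}\le2^{-k}+\tfrac12d_{k-1},
$$
which implies that $\sum_kd_k<\infty$. The strong limits of $u_k$ and $u_k^*$ therefore exist. They are mutually adjoint isometries, so $u=\lim u_k$ is a unitary operator in $B''$.

We can now compute the norm limit $\theta(a)$ in the strong topology. By part (iii) of Theorem \ref{mult},
$$
\theta(a)=uWaW^*u^*,\quad a\in A.
$$
Put $U_k=u_k^*uW$. Then $U_k\to W$ strongly, which gives (c). Next,
\begin{equation}\label{inner}
U_kaU_k^*=u_k^*\theta(a)u_k\in B,
\end{equation}
which gives (a). By \eqref{tail}, $\|U_ka_jU_k^*-\psi_{n_k}(a_j)\|\le2^{1-k}$ for $j\le k$. Thus (b) holds with the bound $\kappa\|a\|$.

In the general case put $A_1=A+\C I$ and $B_1=B+\C I$. If $I\notin A$, then $\|a\|\le2\|a+\la I\|$ for $a\in A$ and $\la\in\C$. So in all cases $A_1\subset_{2\g}B_1$, and we apply the above construction to this pair. It remains to check (a) when $I\notin B$. Let $\chi$ be the character of $B_1$ with kernel $B$. By \eqref{inner}, the $*$-homomorphism $a\mapsto\chi(U_kaU_k^*)$ from $A$ to $\C$ does not depend on $k$. Also,
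$$
|\chi(U_kaU_k^*)|\le\dist(U_kaU_k^*,B)\le\|U_kaU_k^*-a\|+\g\|a\|.
$$
By (b), the norm of this homomorphism is at most $(c+1)\g$, which is less than $1$ if $\g_0$ is small. Hence the homomorphism vanishes, that is, $U_kAU_k^*\subset B$.
\end{proof}

The order of the estimate in (b) cannot be improved for any pair of algebras. Indeed, if (a) holds and (b) holds with a number $\beta$ in place of $c\g$, then $A\subset_\beta B$.

We pass to close algebras.

\begin{thm}\label{close}
Suppose that, in addition to the hypotheses of Theorem {\rm\ref{main}}, $B\subset_\g A$. Then the operators $U_k$ can be chosen so that $U_kAU_k^*=B$ for all $k$.
\end{thm}

\begin{proof}
The algebra $B$ is separable. Otherwise, by Riesz's lemma, its unit ball would contain an uncountable $\frac12$-separated set, and approximating this set by elements of $A$ would contradict the separability of $A$.

Suppose that both algebras contain $I$, and let $\{b_j\}$ be dense in the unit ball of $B$. At step $k$ of the preceding proof, choose $x_{jk}\in A$ such that
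$$
\|x_{jk}-u_{k-1}^*b_ju_{k-1}\|\le2\g,\quad j\le k.
$$
Include these elements in $X_k$. Since $\|x_{jk}\|<2$, we can take $n_k$ so large that $\|\psi_{n_k}(x_{jk})-x_{jk}\|\le2\kappa$. As $\|u_k-u_{k-1}\|\le6\kappa$, inequality \eqref{tail} yields
$$
\|\theta(x_{jk})-b_j\|\le2^{1-k}+\|\psi_{n_k}(x_{jk})-u_k^*b_ju_k\|\le2^{1-k}+14\kappa+2\g.
$$
We have $14\kappa+2\g<\frac12$. Thus the unit ball of $B$ lies within distance $\frac12$ of the closed subspace $\theta(A)\subset B$. By Riesz's lemma, $\theta(A)=B$, and \eqref{inner} gives the result.

In the general case we obtain $U_kA_1U_k^*=B_1$ and $U_kAU_k^*\subset B$. If one of the algebras $A$, $B$ contains $I$, then the other contains an invertible operator, and hence also contains $I$. So the codimension of $A$ in $A_1$ equals that of $B$ in $B_1$, and $U_kAU_k^*=B$.
\end{proof}

The existence of a unitary operator that conjugates $A$ onto $B$ is the spatial theorem of \cite{CSSWW}. What Theorem \ref{close} adds to it is the quantitative information in (b) and (c).

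\section{\bf Perturbations on a nonseparable Hilbert space}

The linear estimate does not depend on the representation.

\begin{thm}\label{any}
Let $A$ and $B$ be $C^*$-algebras on an arbitrary Hilbert space. Suppose that $A$ is separable and nuclear and $A\subset_\g B$, where $0<\g\le\g_0$. Then there are injective $*$-homomorphisms $\theta_k:A\to B$ such that
$$
\limsup_{k\to\infty}\|\theta_k(a)-a\|\le c\g\|a\|,\quad a\in A.
$$
If also $B\subset_\g A$, they can be chosen surjective.
\end{thm}

\begin{proof}
Choose a separable $C^*$-subalgebra $B_0\subset B$ with $A\subset_\g B_0$. If $B\subset_\g A$, then $B$ is separable, as above, and we take $B_0=B$. Represent the $C^*$-algebra generated by $A$ and $B_0$ faithfully on a separable Hilbert space and apply Theorem \ref{main} or Theorem \ref{close}.
\end{proof}

The spatial assertions, on the other hand, fail without the separability of $H$.

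\begin{thm}\label{ex}
For every $\g>0$ there are $\g$-close separable unital AF algebras $A$ and $B$ on a Hilbert space $H$ of dimension $2^{\aleph_0}$ such that

{\rm(i)} no unitary operator $U$ on $H$ satisfies $UAU^*=B$;

{\rm(ii)} no unitary operator $U\in(A\cup B)''$ satisfies $UAU^*\subset B$;

{\rm(iii)} every $*$-isomorphism $\theta$ of $A$ onto $B$ satisfies $\sup_{\|a\|\le1}\|\theta(a)-a\|=2$.
\end{thm}

Let $\Omega$ be the Cantor space of all subsets of $\{1,2,\dots\}$. For $t\in\Omega$, let $S(t)$ be the set of those $k\in t$ for which the next element of $t$ exists and is even.

\begin{lem}\label{sel}
There is no sequence of continuous functions $g_k:\Omega\to\C$ such that $g_k(t)-\mathbf 1_{S(t)}(k)\to0$ as $k\to\infty$ for every $t\in\Omega$.
\end{lem}

\begin{proof}
Given continuous functions $g_k$, we construct integers $1=k_1<k_2<\cdots$. Suppose that $t_j=\{k_1,\dots,k_j\}$ is defined. Choose $N_j\ge k_j$ so that
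$$
|g_{k_j}(t)-g_{k_j}(t_j)|\le\tfrac14\quad\mbox{whenever}\quad t\cap[1,N_j]=t_j.
$$
Take $k_{j+1}>N_j$ even if $|g_{k_j}(t_j)-1|\ge\frac12$, and odd otherwise. In the second case $|g_{k_j}(t_j)|\ge\frac12$. For $t=\{k_1,k_2,\dots\}$ we then have $|g_{k_j}(t)-\mathbf 1_{S(t)}(k_j)|\ge\frac14$ for all $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ex}]
Let $\M=\bigotimes_{k\ge1}M_2$, and let $\M_n$ be the product of the first $n$ factors. The algebra $\M$ acts irreducibly on the infinite tensor product $H_0$ of copies of $\C^2$ with reference vector $\xi_0=e_1\otimes e_1\otimes\cdots$. Let $0<\e\le\min\{\g/2,1\}$ and let $\rho\in M_2$ be the rotation through the angle $\e$. For a set $S$ of positive integers, let $\alpha_S$ be the automorphism of $\M$ that conjugates the $k$th factor by $\rho$ if $k\in S$ and fixes it otherwise.

The algebra $D=C(\Omega,\M)$ is separable, unital and AF. For $t\in\Omega$ it has two irreducible representations on $H_0$:
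$$
\s_t(f)=\alpha_{S(t)}(f(t)),\qquad\tau_t(f)=f(t).
$$
Fix a dense sequence of distinct points $\omega_j\in\Omega$. Put $m(\omega_j)=j+1$, and put $m(t)=1$ at all other points. Let $H_t$ be the sum of $m(t)$ copies of $H_0$, and let $H=\bigoplus_{t\in\Omega}H_t$. Denote by $\s$ and $\tau$ the faithful representations of $D$ on $H$ that act on each copy of $H_0$ in $H_t$ as $\s_t$ and $\tau_t$, respectively. We set
$$
A=\s(D),\qquad B=\tau(D).
$$

To see that $A$ and $B$ are $\g$-close, define for $f\in C(\Omega,\M_n)$
$$
\tilde f(t)=\alpha_{S(t\cap[1,n])}(f(t)).
$$
Since $t\cap[1,n]$ is a locally constant function of $t$, the map $f\mapsto\tilde f$ is an automorphism of $C(\Omega,\M_n)$. The sets $S(t)\cap[1,n]$ and $S(t\cap[1,n])$ can differ only in the largest element of $t\cap[1,n]$. Therefore
$$
\|\s(f)-\tau(\tilde f)\|\le2\|\rho-I\|\,\|f\|\le\g\|f\|.
$$
The union of the algebras $C(\Omega,\M_n)$ is dense in $D$, so $A\subset_\g B$ and $B\subset_\g A$.

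All three assertions will follow from one claim: {\it there is no $*$-homomorphism $\beta:D\to D$ such that $\tau_t\circ\beta$ is unitarily equivalent to $\s_t$ for every $t\in\Omega$.}

Let $p_k\in D$ be the constant function whose value is the projection onto $\C e_2$ in the $k$th factor. If $\xi$ and $\xi'$ belong to $\M_n\xi_0$ and $k>n$, then $(\s_t(p_k)\xi,\xi')=\mathbf 1_{S(t)}(k)\,(\xi,\xi')\sin^2\e$. Hence, for each $t$,
$$
\s_t(p_k)-\mathbf 1_{S(t)}(k)(\sin^2\e)I\to0
$$
in the weak operator topology. This property is preserved by unitary equivalence. If $\beta$ existed, the continuous functions
$$
g_k(t)=(\sin\e)^{-2}\big(\beta(p_k)(t)\,\xi_0,\xi_0\big)
$$
would thus contradict Lemma \ref{sel}. The claim is proved.

(i) If $UAU^*=B$, then $U\s(f)U^*=\tau(\beta(f))$ for an automorphism $\beta$ of $D$. On the center $C(\Omega)$ of $D$, this automorphism is composition with a homeomorphism $h$ of $\Omega$. The joint eigenspace of the center that corresponds to evaluation at $h(t)$ is $H_{h(t)}$ in the representation $\s$, and it is $H_t$ in the representation $\tau\circ\beta$. So $U$ maps $H_{h(t)}$ onto $H_t$, and it intertwines $m(h(t))$ copies of $\s_{h(t)}$ with $m(t)$ copies of $\tau_t\circ\beta$. Both $\s_{h(t)}$ and $\tau_t\circ\beta$ are irreducible. Hence they are equivalent and $m(h(t))=m(t)$. It follows that $h$ fixes every point $\omega_j$, and so $h$ is the identity. This contradicts the claim.

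(ii) If $UAU^*\subset B$, then $U\s(f)U^*=\tau(\beta(f))$ for a $*$-homomorphism $\beta:D\to D$. If moreover $U\in(A\cup B)''$, then every copy of $H_0$ reduces $U$. The restriction of $U$ to a copy inside $H_t$ intertwines $\s_t$ with $\tau_t\circ\beta$, which again contradicts the claim.

(iii) Write $\theta\circ\s=\tau\circ\beta$, where $\beta$ is an automorphism of $D$, and suppose that the supremum is less than $2$. Then for each $t$ the pure states $(\s_t(\cdot)\xi_0,\xi_0)$ and $(\tau_t(\beta(\cdot))\xi_0,\xi_0)$ are at distance less than $2$. By a theorem of Glimm and Kadison \cite{GK}, such pure states generate unitarily equivalent representations. This contradicts the claim as well.
\end{proof}

The algebra generated by $A$ and $B$ is separable, so assertion (iii) can also be realized on a separable Hilbert space. It shows that the pointwise estimate in Theorem \ref{close} cannot be made uniform on the unit ball with any bound better than the trivial one. The failure of uniform estimates was discovered by Johnson \cite{J1} for the tensor product of $C[0,1]$ with the compact operators.

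\end{document}
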